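\documentclass{amsart}
\usepackage{mathrsfs}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\def\rd{\text{\rm d}}
\def\re{\text{\rm e}}
\def\ri{\text{\rm i}}
\def\Imag{\operatorname{Im}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}

\begin{document}

\title[Random Stieltjes series with arbitrary coefficients]{Localisation and Pad\'e approximation for random Stieltjes series with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a Stieltjes continued fraction whose coefficients are independent and have a common distribution on $(0,\infty)$. Assuming only that this distribution is not a point mass, we prove that the measure representing $S$ is almost surely purely atomic, and we find the rate at which its orthonormal polynomials decay at every atom. We show that the diagonal Pad\'e approximants converge at twice the Lyapunov rate everywhere off the cut, and also on the cut outside a set of Hausdorff dimension zero. This strengthens a theorem of Marklof, Tourigny \& Wo{\l}owski (2007) on gamma-distributed coefficients. The same proof gives localisation in the one-dimensional Anderson model for every non-constant independent, identically distributed potential, with no moment or regularity condition.
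\end{abstract}

\maketitle

\section{Introduction}

Let $s_1,s_2,\ldots$ be positive numbers with a divergent sum, and put $\RR_-:=(-\infty,0]$. By Stieltjes' theorem, there is a measure $\sigma$ on $[0,\infty)$ such that
\begin{equation}
S(t):=\cfrac{1}{s_1+\cfrac{t}{s_2+\cfrac{t}{s_3+\cdots}}}=\int_0^\infty\frac{\sigma(\rd\lambda)}{1+\lambda t}\,,\quad t\in{\mathbb C}\backslash\RR_-\,.
\label{fraction}
\end{equation}
Stopping the fraction at $s_n$ produces the diagonal or near-diagonal Pad\'e approximant $S_n=P_n/Q_n$ of the moment series of $\sigma$. Its denominator is given by $Q_n=s_nQ_{n-1}+tQ_{n-2}$, with $Q_{-1}=0$ and $Q_0=1$.

Marklof, Tourigny \& Wo{\l}owski (2007) took the $s_n$ to be independent and gamma-distributed. Their main theorem gives the limiting density of the poles of $S_n$ in closed form. It also states that, almost surely, $\sigma$ is singular with support $[0,\infty)$, and that $S-S_n$ decays at an explicit exponential rate for Lebesgue-almost every $t$ off the cut. They obtained singularity and exponential convergence for other distributions too, under moment conditions. Three questions remain.
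\begin{enumerate}
\item Can $\sigma$ have a singular continuous part?
\item Does the rate hold at every $t$ off the cut, and what happens on the cut?
\item Which assumptions on the distribution are really needed?
\end{enumerate}
We answer all three. After introducing the operator and the matrix products on which the proofs rest, we state the results in \S\ref{resultsSubsection}.

\subsection{The Jacobi operator}
From now on, the $s_n$ are independent with a common distribution $\mu$ on $(0,\infty)$ that is not a point mass. We use the variable $E$ defined by
$$
t=-1/E^2\,,\quad \lambda=E^2\,.
$$
The half-plane $\Imag E>0$ corresponds to ${\mathbb C}\backslash\RR_-$, and the half-line $E>0$ to the cut. The numbers $u_j:=E^{j-1}Q_{j-1}(t)$ satisfy
\begin{equation}
u_{j+1}+u_{j-1}=Es_j\,u_j\,,\quad u_0=0\,,\;\;u_1=1\,.
\label{recurrence}
\end{equation}
Let $\mathscr J$ be the Jacobi matrix with zero diagonal and off-diagonal entries $(s_js_{j+1})^{-1/2}$, $j\ge1$. Almost surely $\sum\sqrt{s_js_{j+1}}=\infty$, so $\mathscr J$ is essentially self-adjoint by Carleman's criterion. Let $\tau$ be the spectral measure of the first basis vector, multiplied by $1/s_1$. It is symmetric, and
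$$
F(E):=\int_\RR\frac{\tau(\rd x)}{E-x}=\frac{S(t)}{E}\,.
$$
Thus $\sigma$ is the image of $\tau$ under $x\mapsto x^2$. The orthonormal polynomials of $\tau$ are the $\sqrt{s_j}\,u_j$, and those of $\sigma$ are
$$
\psi_k(\lambda):=\sqrt{s_{2k+1}}\,u_{2k+1}(E)\,,\quad k\ge0\,.
$$
A real number $E$ is an atom of $\tau$ if and only if $\sum s_ju_j(E)^2<\infty$. For these classical facts, see Akhiezer (1965).

\subsection{Transfer matrices and the Lyapunov exponent}
We treat two cases of the equation
\begin{equation}
u_{j+1}+u_{j-1}=d_j(E)\,u_j
\label{general}
\end{equation}
together. In both, $(\omega_j)_{j\in{\mathbb Z}}$ is a sequence of independent, identically distributed, non-constant random variables.
\begin{itemize}
\item In the \emph{Stieltjes case}, $\omega_j=s_j$ and $d_j(E)=Es_j$. The \emph{admissible} energies are the $E>0$.
\item In the \emph{Anderson case}, $\omega_j=V_j\in\RR$ and $d_j(E)=E-V_j$. Every real $E$ is admissible.
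\end{itemize}
We call the distribution \emph{light} if $\EE\ln^+|\omega_1|<\infty$, and \emph{heavy} otherwise.

Intervals $(l,r]$ of sites are intervals of integers. Set
$$
A_j:=\begin{pmatrix}d_j(E)&-1\\1&0\end{pmatrix},\quad T(l,r):=A_r\cdots A_{l+1}\,,\quad T_n:=T(0,n)\,.
$$
For a solution of (\ref{general}), the vectors $U_j:=(u_{j+1},u_j)^{\mathsf T}$ satisfy $U_r=T(l,r)U_l$. We have
\begin{equation}
T(l,r)=\begin{pmatrix}D(l,r)&-D(l+1,r)\\D(l,r-1)&-D(l+1,r-1)\end{pmatrix},
\label{entries}
\end{equation}
where $D(l,r)$ is the tridiagonal determinant with diagonal $d_{l+1},\ldots,d_r$ and off-diagonal entries $-1$, and $D(l,l)=1$, $D(l,l-1)=0$. For $r>l$, it is a multiple of the characteristic polynomial of a real symmetric matrix, so its zeros are real.

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Recall that $\|g^{-1}\|=\|g\|\ge1$ when $\det g=1$. The \emph{Lyapunov exponent} is
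$$
\gamma(E):=\inf_{n\ge1}\frac1n\,\EE\ln\|T_n(E)\|\,,\quad E\in{\mathbb C}\,.
$$
For a light distribution, $\gamma$ is finite. It is upper semicontinuous, being an infimum of continuous functions. For each fixed $E$, it is the limit of $n^{-1}\ln\|T_n(E)\|$, both almost surely and in mean (Furstenberg \& Kesten 1960).

For a heavy distribution, $\gamma=\infty$, except at $E=0$ in the Stieltjes case. To see this, use $\|T_n\|\ge\|A_1\|/\|T(1,n)\|$ on an event where $\omega_2,\ldots,\omega_n$ are bounded.

In the Stieltjes case $\gamma$ is even, and we put $\gamma_\mu(t):=\gamma(E)$ for $t=-1/E^2$.

The following estimate takes the place of a moment condition. The essential point is that its right-hand side does not depend on $R$.

\begin{proposition}
Let $I$ be a compact set of admissible energies. There are constants $C$ and $\rho\in(0,1)$ such that, for all $E\in I$, $k\ge1$, $R\ge2$ and all unit vectors $\xi,\eta\in\RR^2$,
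$$
\PP\left(\|T_k\|\le R\;\text{ and }\;|\langle\eta,T_k\xi\rangle|\le R^{-5}\right)\le C\rho^k\,.
$$
Moreover, $\inf_I\gamma>0$.
\label{keyProposition}
\end{proposition}

We prove this in Appendix \ref{keyAppendix}.

\subsection{Arbitrary distributions: statement of the main results}
\label{resultsSubsection}
Let $s_*$ be the infimum of the support of $\mu$, and let $\lambda_*:=4/s_*^2\in(0,\infty]$.

\begin{theorem}
Let the $s_n$ be independent, with a common distribution $\mu$ on $(0,\infty)$ that is not a point mass. Then $\gamma_\mu(t)\in(0,\infty]$ for every $t\ne0$, and the following statements hold almost surely.
\begin{enumerate}
\item The measure $\sigma$ is purely atomic, and its support is the closure of $(0,\lambda_*)$. Every atom $\lambda$ is positive and satisfies
$$
\lim_{n\to\infty}\frac1n\ln\sum_{k\ge n}\psi_k(\lambda)^2=-4\gamma_\mu(-1/\lambda)\,.
$$
If $\mu$ is heavy then, more precisely,
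$$
\ln\left(|Q_n(-1/\lambda)|+|Q_{n-1}(-1/\lambda)|\right)\sim-\sum_{j=1}^n\ln^+s_j\quad\text{as $n\to\infty$}\,.
$$
\item Uniformly on compact subsets of ${\mathbb C}\backslash\RR_-$,
\begin{equation}
\lim_{n\to\infty}\frac{\ln|S(t)-S_n(t)|}{n}=-2\gamma_\mu(t)\,.
\label{rate}
\end{equation}
\item For every $t<0$ outside a set of Hausdorff dimension zero, $S$ has the same finite non-tangential limit $S(t)$ from both sides of the cut, and (\ref{rate}) holds. On the other hand, $S_n(t)$ is unbounded for all $t$ in a dense $G_\delta$ subset of $(-\infty,-1/\lambda_*)$.
\end{enumerate}
\label{mainTheorem}
\end{theorem}

The one hypothesis is necessary, because constant coefficients give an absolutely continuous $\sigma$. The last assertion shows that the exceptional set on the cut cannot be removed. For heavy $\mu$, equation (\ref{rate}) says that the convergence is faster than any exponential; we do not give a finer asymptotic formula for the error in that case.

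\begin{theorem}
Let the $V_j$, $j\in{\mathbb Z}$, be independent real random variables with a common distribution that is not a point mass, and let
$$
(H\phi)_j:=\phi_{j+1}+\phi_{j-1}+V_j\phi_j\,,\quad\phi\in\ell^2({\mathbb Z})\,.
$$
Almost surely, $H$ has pure point spectrum, and every eigenfunction $\phi$, with eigenvalue $E$, satisfies
$$
\lim_{|x|\to\infty}\frac{\ln(|\phi_x|+|\phi_{x+1}|)}{|x|}=-\gamma(E)\in[-\infty,0)\,.
$$
If the distribution is heavy, then
$$
\ln\left(|\phi_{\pm x}|+|\phi_{\pm(x+1)}|\right)\sim-\sum_{j=1}^x\ln^+|V_{\pm j}|\quad\text{as $x\to+\infty$}\,.
$$
Finally, for each compact interval $I$ there is $c>0$ such that, almost surely, $\sum|\phi_0\phi_x|=O(\re^{-c|x|})$. Here the sum runs over the members of an orthonormal eigenbasis whose eigenvalues lie in $I$.
\label{andersonTheorem}
\end{theorem}

\subsection{Relation to other work}
The atomic nature of $\sigma$ is a form of Anderson localisation on the half-line, a question that Marklof \emph{et al.} (2007) explicitly set aside. For the operator $H$, localisation needs no moment condition if the distribution has a bounded density (Aizenman \& Molchanov 1993). Without regularity, it was proved by Carmona, Klein \& Martinelli (1987) under the condition $\EE|V_0|^\varepsilon<\infty$ for some $\varepsilon>0$.

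Shubin, Vakilian \& Wolff (1998) gave an approach through harmonic analysis. Single-scale proofs were found by Bucaj \emph{et al.} (2019), Jitomirskaya \& Zhu (2019) and Gorodetski \& Kleptsyn (2021). Rangamani (2019) and Macera \& Sodin (2022) allow independent random hopping, and the latter also treat the half-line. All these results on singular distributions assume at least a power moment. With such a moment, one would expect their methods to adapt to $\mathscr J$, although its entries are not independent.

The weakest hypothesis that we know of is due to Hurtado (2025), who requires $\EE(\ln^+|V_0|)^p<\infty$ for some $p>11$ and describes his theorem as a partial answer to a conjecture of Macera and Sodin. Theorem \ref{andersonTheorem} removes the moment condition altogether, and so includes the case of an infinite Lyapunov exponent.

Several of our tools are borrowed.
\begin{itemize}
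\item The use of a contraction in $L^2(\RR^2)$ goes back to Furstenberg (1963) and, for localisation, to Shubin \emph{et al.} (1998).
\item The way of passing from one energy to all energies in lemma \ref{resonanceLemma} is that of Macera \& Sodin (2022).
\item Lemma \ref{upperLemma} is a version of a theorem of Craig \& Simon (1983).
\item Gou\"ezel (2022) and P\'eneau (2024, 2026) used a pivoting technique to show, for a fixed distribution of the increments, that cancellations in random products can be controlled without moments. Lemma \ref{heavyLemma} and proposition \ref{growthProposition} are in that spirit, but they are uniform in the energy and are proved differently.
\end{itemize}
The main new step is to isolate the effect of the heavy tail in an event that does not involve the energy, namely that two exceptionally large coefficients lie close together. This event is not very unlikely, but it has to be excluded only once at each scale. Outside it, proposition \ref{keyProposition} gives failure probabilities small enough for every union bound that we need.

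The estimates at a fixed energy are derived in \S\ref{growthSection}. In \S\ref{localisationSection} we deduce the first statement of theorem \ref{mainTheorem}, together with theorem \ref{andersonTheorem}. The Pad\'e approximants are studied in \S\ref{convergenceSection}, and \S\ref{gammaSection} returns to the gamma distribution.

\section{The growth of the transfer matrices}
\label{growthSection}

We begin with an upper bound that holds at all real energies at once.

\begin{lemma}
Let the distribution be light. Almost surely, for every real $E$,
$$
\limsup_{n\to\infty}\frac1n\ln\|T_n(E)\|\le\gamma(E)\,.
$$
Also, $\gamma(E+\ri\varepsilon)\to\gamma(E)$ as $\varepsilon\to0+$.
\label{upperLemma}
\end{lemma}

\begin{proof}
If $x$ is real and $\Imag z>0$, the area of the triangle with vertices $E,x,z$ shows that $|E-x|\Imag z\le|z-x|\,|z-E|$. The entries of $T_n$ have degree at most $n$ and real zeros. Hence
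$$
\|T_n(E)\|_2\le\left(\frac{|z-E|}{\Imag z}\right)^n\|T_n(z)\|_2\,.
$$
Almost surely, $n^{-1}\ln\|T_n(z)\|\to\gamma(z)$ for all $z$ with rational coordinates. Let such $z$ tend to $E$ with $|z-E|/\Imag z\to1$. Upper semicontinuity gives the first claim. Taking $z=E+\ri\varepsilon$ gives $\gamma(E)\le\gamma(E+\ri\varepsilon)$, and upper semicontinuity then gives the second.
\end{proof}

Now fix a non-empty compact set $I$ of admissible energies; it need not be an interval. Choose $C_I\ge1$ so large that the \emph{weights} $y_j:=\ln(2+|\omega_j|)+C_I$ satisfy
\begin{equation}
y_j-2C_I\le\ln\|A_j(E)\|\le y_j\quad\text{for all $E\in I$}\,.
\label{weights}
\end{equation}
Put $\Sigma(l,r):=\sum_{l<j\le r}y_j$. For an interval $B=(l,r]$, we also write $\Sigma(B)$ and $T(B)$.

\begin{lemma}
If the distribution is heavy, then $\ln\|T_k(E)\|/\Sigma(0,k)\to1$ in probability as $k\to\infty$, uniformly in $E\in I$.
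\label{heavyLemma}
\end{lemma}

The proof is in Appendix \ref{heavyAppendix}. To treat both kinds of distribution together, fix a number $\kappa$ and set
$$
G(l,r):=\begin{cases}\kappa\,(r-l)&\text{in the light case, where $0<\kappa<\inf_I\gamma$}\,,\\ \kappa\,\Sigma(l,r)&\text{in the heavy case, where $0<\kappa<1$}\,.\end{cases}
$$
Then $G$ is additive over adjacent intervals and does not depend on $E$. In both cases $G(l,r)\ge\kappa(r-l)$.

Let the \emph{scale} $n$ be a large power of $2$. Let $q\ge1$ be the least number such that $\PP(y_1>q)\le n^{-2/3}$; then $\PP(y_1\ge q)\ge n^{-2/3}$. Set
$$
w:=\lfloor n^{1/20}\rfloor\,,\quad L:=\lfloor n^{4/5}\rfloor\,,\quad R:=\re^{wq}>2\,.
$$
A site $j$ is \emph{high} if $y_j>q$. An interval is \emph{sparse} if any two of its high sites are more than $2w$ apart. An event is \emph{negligible} if its probability is $O(\exp(-cn^{1/30}))$ for some $c>0$, uniformly in $E\in I$ and in the sites involved. Our unions will contain only polynomially many such events, and so will again be negligible.

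\begin{proposition}
Let $E\in I$. Outside a negligible event, every sparse interval $(l,r]\subset(-4n,4n]$ has the following properties.
\begin{enumerate}
\item If $l+w\le x\le r-w$, then $\|T(l,r)\|\ge R^{-6}\,\|T(l,x)\|\,\|T(x,r)\|$.
\item If $r-l\ge w$ and $(l,l+w]$ contains no high site, then $|T(l,r)e_1|\ge R^{-6}\|T(l,r)\|$, where $e_1=(1,0)^{\mathsf T}$.
\item If $r-l\ge n/4$, then $\|T(l,r)\|\ge R^7\re^{G(l,r)}$.
\end{enumerate}
\label{growthProposition}
\end{proposition}

\begin{proof}
Let $l\le j\le r-w$. Take unit vectors $v$ and $\eta$ that are maximally stretched by $T(l,j)$ and $T(j+w,r)$ respectively, and let $\xi:=T(l,j)v/\|T(l,j)\|$. Then
$$
|T(l,r)v|\ge\|T(j+w,r)\|\;|\langle\eta,T(j,j+w)\xi\rangle|\;\|T(l,j)\|\,.
$$
The vectors $\xi$ and $\eta$ are independent of the sites in the window $(j,j+w]$. If this window has no high site, then $\|T(j,j+w)\|\le R$. So, by proposition \ref{keyProposition}, outside a negligible event
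\begin{equation}
|T(l,r)v|\ge R^{-5}\,\|T(l,j)\|\,\|T(j+w,r)\|
\label{window}
\end{equation}
for all $l,j,r$ whose window has no high site.

In a sparse interval, one of the windows $(x-w,x]$ and $(x,x+w]$ has no high site. Absorbing that window into the adjacent product costs a further factor $R$, which proves (1). For (2), take $j=l$ and $v=e_1$ in (\ref{window}).

To prove (3), divide $(l,r]$ into $\nu:=\lfloor(r-l)/L\rfloor$ consecutive blocks $B_i$, with deterministic lengths $|B_i|\in[L,2L)$. The number $\nu$ is of order $n^{1/5}$. Repeated use of (1) gives
\begin{equation}
\ln\|T(l,r)\|\ge\sum_{i=1}^\nu\ln\|T(B_i)\|-6\nu\ln R\,.
\label{blocks}
\end{equation}
The terms of the sum are independent and non-negative. Below we estimate them without conditioning on sparseness.

\emph{The light case.} Markov's inequality gives $q\le n^{2/3}\,\EE y_1$. Hence $\ln R=o(L)$ and $\nu\ln R=o(n)$. Let
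$$
Z_i:=\min\left\{\ln\|T(B_i)\|,\;2|B_i|\,\EE y_1\right\}\,.
$$
By the definition of $\gamma$ and the law of large numbers in $L^1$,
$$
\EE Z_i\ge\gamma(E)|B_i|-\EE\left(\Sigma(B_i)-2|B_i|\,\EE y_1\right)^+\ge(\gamma(E)-o(1))\,|B_i|\,,
$$
uniformly in $E\in I$. Fix $\kappa'$ with $\kappa<\kappa'<\inf_I\gamma$. By Hoeffding's inequality, $\sum Z_i\ge\kappa'(r-l)$ outside an event of probability $O(\re^{-c\nu})$. Together with (\ref{blocks}), this proves (3).

\emph{The heavy case.} Put $\theta:=w^2q$ and $\bar y:=\EE\min\{y_1,\theta\}$. Since $\bar y\ge qn^{-2/3}$, we have $L\bar y/\theta\ge cn^{1/30}$. Chernoff's bounds show that, outside a negligible event, every block satisfies
\begin{equation}
\tfrac12L\bar y\le\sum_{j\in B_i}\min\{y_j,\theta\}\le4L\bar y\,.
\label{chernoff}
\end{equation}
In particular $\Sigma(l,r)\ge\nu L\bar y/2$, and so $\nu\ln R=\nu\theta/w=o(\Sigma(l,r))$.

Fix a small $\varepsilon>0$. We claim that, for large $n$, every block satisfies
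\begin{equation}
\ln\|T(B_i)\|\ge(1-\varepsilon)\Sigma(B_i)-4L\bar y\,.
\label{crude}
\end{equation}
Divide $B_i$ into pieces with lengths in $[w,2w)$. By sparseness, each piece has at most one high site. If a piece contains a site with $y_j>\theta$, then by (\ref{weights}) the logarithm of the norm of its transfer matrix is at least $y_j-2C_I-2wq$. Apply (1) at the ends of these pieces only, and bound the norms of the remaining products below by $1$. There are at most two cuts for each such piece, so
$$
\ln\|T(B_i)\|\ge\sum_{j\in B_i:\;y_j>\theta}(y_j-2C_I-14wq)\ge(1-\varepsilon)\sum_{j\in B_i:\;y_j>\theta}y_j\,.
$$
The upper bound in (\ref{chernoff}) now gives (\ref{crude}).

By lemma \ref{heavyLemma}, for large $n$ each block satisfies $\ln\|T(B_i)\|\ge(1-\varepsilon)\Sigma(B_i)$ with probability at least $1-\varepsilon$. By Hoeffding's inequality, outside a negligible event at most $2\varepsilon\nu$ blocks fail to do so. For those we use (\ref{crude}), and obtain
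$$
\sum_{i=1}^\nu\ln\|T(B_i)\|\ge(1-\varepsilon)\Sigma(l,r)-8\varepsilon\nu L\bar y\ge(1-17\varepsilon)\,\Sigma(l,r)\,.
$$
Choosing $17\varepsilon<1-\kappa$ and using (\ref{blocks}), we arrive at (3).
\end{proof}

\section{Localisation}
\label{localisationSection}

We keep $I$ and $\kappa$ fixed. The next lemma converts bounds on norms into bounds on solutions.

\begin{lemma}
If $E$ is real and $l<x<r$, then every real solution of (\ref{general}) satisfies
$$
|U_x|\le\frac{\|T(x,r)\|\,|U_l|+\|T(l,x)\|\,|U_r|}{\|T(l,r)\|}\,.
$$
\label{threePointLemma}
\end{lemma}

\begin{proof}
Let $\xi$ be a unit vector maximally stretched by $T(l,r)$, and let $\zeta$ be a unit vector orthogonal to $T(l,r)\xi$. Put $X:=T(l,x)\xi$ and $X':=T(x,r)^{-1}\zeta$. Transfer matrices preserve the determinant $\wedge$ of a pair of vectors. Hence
$$
|X\wedge X'|=\|T(l,r)\|\,,\quad|U_x\wedge X|\le|U_l|\,,\quad|U_x\wedge X'|\le|U_r|\,.
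$$
Now use $(X\wedge X')\,U_x=(U_x\wedge X')\,X-(U_x\wedge X)\,X'$.
\end{proof}

At scale $n$, we define two kinds of \emph{resonant set}.

First, let $-4n\le l<x<r\le4n$, with $x-l\ge n/4$ and $r-x\ge n/4$. If $(l,r]$ is sparse, let ${\mathcal B}(l,x,r)$ consist of those $E\in I$ for which
$$
\|T(l,r)\|_2\le\sqrt2\,\re^{G(x,r)}\|T(l,x)\|_2\quad\text{or}\quad\|T(l,r)\|_2\le\sqrt2\,\re^{G(l,x)}\|T(x,r)\|_2\,.
$$
Otherwise, let this set be empty. By lemma \ref{threePointLemma}, if $(l,r]$ is sparse and $E\in I\backslash{\mathcal B}(l,x,r)$, then
\begin{equation}
|U_x|\le\re^{-G(l,x)}|U_l|+\re^{-G(x,r)}|U_r|\,.
\label{threePoint}
\end{equation}

Second, let $n/4\le k\le n/2$. If $(0,k]$ is sparse and $(0,w]$ has no high site, let ${\mathcal B}_0(k)$ consist of those $E\in I$ for which $|T_ke_1|\le\re^{G(0,k)}$. Otherwise, let it be empty.

These sets depend only on the sites in $(l,r]$ and $(0,k]$ respectively; we call this interval the \emph{base} of the set. By proposition \ref{growthProposition} and the inequality $R>2$, the event that a given $E\in I$ belongs to a given resonant set is negligible.

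\begin{lemma}
Almost surely, at all sufficiently large scales, $(-4n,4n]$ is sparse, $(0,w]$ has no high site, and any two resonant sets with disjoint bases are disjoint.
\label{resonanceLemma}
\end{lemma}

\begin{proof}
The first two properties fail with probability $O(nw\,n^{-4/3}+wn^{-2/3})$. This is summable over the powers of $2$.

A resonant set is defined by at most two polynomial inequalities of degree $O(n)$ in $E$. It is therefore the intersection of $I$ with a union of $O(n)$ closed intervals. In each of these intervals that meets $I$, mark the least point of $I$.

Suppose that $E$ lies in two resonant sets. For each set, choose one of its intervals that contains $E$. The larger of the two marked points then belongs to both sets. Hence, if two resonant sets meet, one of them contains a marked point of the other.

When the bases are disjoint, the marked points of each set are independent of the other set. Conditioning on these points shows that the event that the sets meet is negligible. There are $O(n^6)$ pairs, so the Borel--Cantelli lemma completes the proof.
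\end{proof}

In the Stieltjes case, fix $c_0\in(0,1]$ with $\mu([c_0,\infty))>0$. Another application of the Borel--Cantelli lemma shows that, almost surely, for all large $j$,
\begin{equation}
\begin{gathered}
\text{each of $(j-\ln^2j,\,j)$ and $(j,\,j+\ln^2j)$ contains}\\
\text{four consecutive sites $k$ with $s_k\ge c_0$.}
\end{gathered}
\label{runs}
\end{equation}

Call a non-zero real solution of (\ref{general}) \emph{tempered} if
\begin{itemize}
\item in the Stieltjes case, it is the solution (\ref{recurrence}) and $s_ju_j^2=O(j^2)$ as $j\to+\infty$;
\item in the Anderson case, it is defined on ${\mathbb Z}$ and $u_j=O(|j|+1)$.
\end{itemize}

\begin{proposition}
Almost surely, every tempered solution at every admissible energy $E$ satisfies, as $x\to+\infty$,
$$
\ln|U_x|\sim\begin{cases}-\gamma(E)\,x&\text{in the light case}\,,\\-\sum_{j=1}^x\ln^+|\omega_j|&\text{in the heavy case}\,.\end{cases}
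$$
\label{decayProposition}
\end{proposition}

\begin{proof}
First let $E\in I$, and take a realisation for which lemma \ref{resonanceLemma} and, in the Stieltjes case, (\ref{runs}) hold. Call a site $j$ \emph{tame} if $s_j,s_{j+1}\ge c_0$; in the Anderson case, call every site tame. At tame sites, $|U_j|=O(|j|+1)$.

At every large scale, $E$ lies in a resonant set whose base is contained in $(-n/4,n/2]$. Indeed, in the Stieltjes case $E\in{\mathcal B}_0(k)$ for any tame $k\in[n/4,n/2]$, because $|T_ke_1|=|U_k|=O(n)$. In the Anderson case $E\in{\mathcal B}(-n/4,0,n/4)$, since otherwise (\ref{threePoint}) would give $0<|U_0|=O(n\re^{-\kappa n/4})$.

By lemma \ref{resonanceLemma}, inequality (\ref{threePoint}) therefore holds for all the permitted triples with $l\ge n/2$. Given a large $x$, choose the scale so that $n\le x<2n$. Taking tame sites $l\in[n/2,3n/4]$ and $r\in[3n,4n]$ shows that $U_x\to0$. Taking instead $l=\lfloor x/2\rfloor$ and $r=2x$ gives
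\begin{equation}
|U_x|\le\re^{-G(\lfloor x/2\rfloor,x)}|U_{\lfloor x/2\rfloor}|+\re^{-G(x,2x)}|U_{2x}|
\label{dyadic}
\end{equation}
for all large $x$, with both coefficients at most $1/4$.

It follows that $|U_{2x}|\le|U_x|$ for large $x$. For otherwise the sequence $f_k:=|U_{2^kx}|$, which satisfies $f_{k+1}\ge4f_k-f_{k-1}$, would be increasing. Hence (\ref{dyadic}) yields
$$
|U_x|\le\tfrac43\,\re^{-G(\lfloor x/2\rfloor,x)}\,|U_{\lfloor x/2\rfloor}|\,.
$$
Iterating, and using the additivity of $G$, we find
\begin{equation}
\ln|U_x|\le-G(0,x)+O(\ln x)\,.
\label{upperDecay}
\end{equation}

We now let the pair $(I,\kappa)$ range over a countable family. Let $I'$ be any compact interval of admissible energies with rational endpoints.
\begin{itemize}
\item In the light case, take $I=\{E\in I':\gamma(E)\ge\kappa'\}$, for all rationals $0<\kappa<\kappa'$ for which this set is non-empty. It is compact because $\gamma$ is upper semicontinuous.
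\item In the heavy case, take $I=I'$ and all rational $\kappa\in(0,1)$. Here $\Sigma(0,x)/x\to\infty$, so $\Sigma(0,x)\sim\sum_{j\le x}\ln^+|\omega_j|$.
\end{itemize}
Then (\ref{upperDecay}) gives the required upper bound on $\ln|U_x|$. The lower bound follows from $|U_x|\ge|U_0|/\|T_x\|$, together with lemma \ref{upperLemma} in the light case and (\ref{weights}) in the heavy case.
\end{proof}

\begin{proof}[Proof of the first statement of theorem \ref{mainTheorem}]
By orthonormality,
$$
\int_\RR\sum_{j\ge1}j^{-2}s_ju_j(E)^2\,\tau(\rd E)<\infty\,.
$$
So the solution (\ref{recurrence}) is tempered for $\tau$-almost every $E>0$, and in particular at every positive atom. By proposition \ref{decayProposition}, it then decays at least exponentially. The recurrence gives
\begin{equation}
s_ju_j^2\le E^{-1}|u_j|\left(|u_{j-1}|+|u_{j+1}|\right),
\label{weighted}
\end{equation}
so $\sum s_ju_j^2<\infty$ and $E$ is an atom. At $E=0$ this sum equals $\sum s_{2k+1}=\infty$, so $\tau(\{0\})=0$. Since $\tau$ is symmetric, both $\tau$ and $\sigma$ are purely atomic.

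Let $\lambda=E^2$ be an atom. The formula for heavy $\mu$ follows from proposition \ref{decayProposition}, since $U_n=(E^nQ_n,E^{n-1}Q_{n-1})^{\mathsf T}$. For any $\mu$, the proposition and (\ref{weighted}) give
$$
\limsup_{n\to\infty}\frac1n\ln\sum_{k\ge n}\psi_k(\lambda)^2\le-4\gamma(E)\,.
$$
For the reverse inequality in the light case, use (\ref{runs}) to find $k\ge n$, with $k=n+o(n)$, such that $s_{2k+1},s_{2k+2},s_{2k+3}\ge c_0$. Then $Ec_0|u_{2k+2}|\le|u_{2k+1}|+|u_{2k+3}|$. Hence $|U_{2k+1}|^2\le C(\psi_k^2+\psi_{k+1}^2)$, and the proposition applies again.

It remains to find the support of $\tau$, which is the spectrum of $\mathscr J$. If $s_*>0$, then $\|{\mathscr J}\|\le2/s_*$. If $s>0$ lies in the support of $\mu$, there are almost surely arbitrarily long runs of sites on which $s_j$ is arbitrarily close to $s$. Plane waves truncated to these runs show that $[-2/s,2/s]$ lies in the spectrum. Letting $s$ tend to $s_*$ along a sequence completes the proof.
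\end{proof}

\begin{proof}[Proof of theorem \ref{andersonTheorem}]
By Shnol's theorem (see Carmona \& Lacroix 1990), the spectral measures of $H$ are carried by the energies that admit a tempered solution. Apply proposition \ref{decayProposition} to $(V_j)$ and to $(V_{-j})$. Every tempered solution then decays at both ends at the stated rate, and so is an eigenfunction. There are only countably many eigenvalues, so the spectrum is pure point. Since every eigenfunction is tempered, the rates hold for all of them.

For the last assertion, let $n\le x<2n$ with $n$ large. By lemma \ref{resonanceLemma}, each $E\in I$ lies outside ${\mathcal B}(-n/4,0,n/4)$ or outside ${\mathcal B}(n/2,x,4n)$. So (\ref{threePoint}) gives, for each eigenfunction with eigenvalue in $I$,
$$
|\phi_0\phi_x|\le\re^{-\kappa n/4}\left[\left(|U_{-n/4}|+|U_{n/4}|\right)|\phi_x|+\left(|U_{n/2}|+|U_{4n}|\right)|\phi_0|\right].
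$$
Sum over the eigenbasis, using the Cauchy--Schwarz inequality and $\sum_\phi\phi_j^2=1$. The result is $O(\re^{-\kappa x/8})$. Negative $x$ are handled by reflection.
\end{proof}

\section{The rate of convergence}
\label{convergenceSection}

This section concerns the Stieltjes case only. Write $D_n:=D(0,n)=E^nQ_n(t)$ and $F_n:=S_n(t)/E=D(1,n)/D_n$. For $k>n$,
\begin{equation}
F_k-F_n=\frac{D(n+1,k)}{D_nD_k}\,.
\label{difference}
\end{equation}
For $k=n+1$, this is the identity $\det T_{n+1}=1$. In general, both sides multiplied by $D_k$ satisfy the same recurrence in $k$, and they vanish at $k=n$.

We shall compare every energy with $E=\ri$, that is, $t=1$. The positive numbers $Q(l,r):=|D(l,r)(\ri)|$ satisfy
$$
Q(l,r)=s_rQ(l,r-1)+Q(l,r-2)=s_{l+1}Q(l+1,r)+Q(l+2,r)\,.
$$
Suppose that $(l',r']\subset(l,r]$ has at least two sites, that $l'-l$ and $r-r'$ are even, and that $s_{l'+1},s_{r'}\ge c_0$. These recurrences then show that
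\begin{equation}
\text{every entry of $T(l',r')(\ri)$ has modulus at most $c_0^{-2}Q(l,r)$}\,.
\label{positive}
\end{equation}
When $l=0$, we may always take $l'=0$, on replacing $c_0$ by $\min\{c_0,s_1\}$.

For a finite set $\Lambda$ of sites, let $D_\Lambda$ be the product of the $D(l,r)$ over its maximal intervals, and put
$$
\Phi_\Lambda(E):=\ln\left|\frac{D_\Lambda(E)}{D_\Lambda(\ri)}\right|=\sum_{x:\;D_\Lambda(x)=0}\ln\left|\frac{E-x}{\ri-x}\right|,
$$
where the zeros are counted with multiplicity. We abbreviate $\Phi_{(0,n]}$ to $\Phi_n$.

\begin{lemma}
Let $\Lambda'$ be obtained from $\Lambda$ by removing $p$ sites.
\begin{enumerate}
\item For $E$ in a compact subset of $\Imag E>0$, we have $|\Phi_{\Lambda'}(E)-\Phi_\Lambda(E)|\le Cp$.
\item Let $E$ lie in a bounded subset of $\RR$, at distance at least $\delta\in(0,1/2]$ from the zeros of $D_\Lambda$. Then $\Phi_{\Lambda'}(E)\le\Phi_\Lambda(E)+Cp\ln(1/\delta)$.
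\end{enumerate}
In each case, $C$ depends only on the set in which $E$ ranges.
\label{interlacingLemma}
\end{lemma}

\begin{proof}
The zeros of $D_\Lambda$ are the eigenvalues of the principal submatrix of $\mathscr J$ indexed by $\Lambda$. By Cauchy's interlacing theorem, the two counting functions differ by at most $p$. Let $f$ be a continuous function of bounded variation that vanishes at $\pm\infty$. Integration by parts shows that the sums of $f$ over the two sets of zeros differ by at most $p$ times its total variation.

For (1), take $f(x)=\ln(|E-x|/|\ri-x|)$. For (2), replace $|E-x|$ by $\max\{|E-x|,\delta\}$. This leaves the sum for $\Lambda$ unchanged and does not decrease the sum for $\Lambda'$. The total variation is then $O(\ln(1/\delta))$.
\end{proof}

\subsection{Away from the cut}

\begin{proof}[Proof of the second statement of theorem \ref{mainTheorem}]
Consider first $t=1$, and write $Q_n$ for $Q_n(1)$. Since $Q_n\ge(1+s_{n-1}s_n)Q_{n-2}$, almost surely
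$$
\liminf_{n\to\infty}\frac1n\ln Q_n\ge\frac12\,\EE\ln(1+s_1s_2)>0\,.
$$
The right-hand side is infinite in the heavy case. In the light case, (\ref{runs}) and (\ref{positive}) provide $r'=n-o(n)$ such that $\|T_{r'}(\ri)\|\le CQ_n\le C\|T_n(\ri)\|$. So in both cases $n^{-1}\ln Q_n\to\gamma(\ri)>0$.

At $t=1$, the even and odd convergents approach $S$ monotonically from opposite sides. By (\ref{difference}), whenever $k\ge n$ and $k-n$ is even,
$$
\frac{s_{k+2}}{Q_kQ_{k+2}}\le|S(1)-S_n(1)|\le\frac1{Q_nQ_{n+1}}\,.
$$
By (\ref{runs}), we can choose $k=n+o(n)$ with $s_{k+2}\ge c_0$. This proves (\ref{rate}) at $t=1$.

Now let $\Imag E>0$. By (\ref{difference}), $(F_k-F_n)D_n^2=D_{\Lambda'}/D_\Lambda$, where $\Lambda=(0,k]$ and $\Lambda'=\Lambda\backslash\{n+1\}$. Apply lemma \ref{interlacingLemma}(1) and let $k\to\infty$. This gives
\begin{equation}
\ln|S(t)-S_n(t)|=\ln|S(1)-S_n(1)|-2\Phi_n(E)+O(1)\,,
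\label{comparison}
\end{equation}
locally uniformly in $E$. The functions $\Phi_n/n$ are harmonic and locally uniformly bounded. In the heavy case, the proof is therefore complete.

In the light case, apply the same lemma to the four entries in (\ref{entries}), to obtain
$$
\ln\|T_n(E)\|=\ln\|T_n(\ri)\|+\Phi_n(E)+O(1)\,.
$$
Thus $\Phi_n(E)/n\to\gamma(E)-\gamma(\ri)$ almost surely, for each fixed $E$. By equicontinuity, convergence on a countable dense set implies almost-sure locally uniform convergence to a non-random harmonic function. By the previous sentence, this function is $\gamma-\gamma(\ri)$. Equation (\ref{rate}) now follows from (\ref{comparison}).

Finally, in the light case $\gamma$ is harmonic and non-negative in the upper half-plane, and $\gamma(\ri)>0$. So it is positive there. With proposition \ref{keyProposition}, this shows that $\gamma_\mu(t)>0$ for all $t\ne0$.
\end{proof}

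\subsection{On the cut}

\begin{lemma}
Almost surely, for every $E>0$ outside a set of Hausdorff dimension zero,
$$
\lim_{k\to\infty}\frac{\ln|D_k(E)|}k=\gamma(E)\quad\text{and}\quad\liminf_{k\to\infty}\frac{\ln|D(k+1,2k)(E)|}k\ge\gamma(E)\,.
$$
\label{cutLemma}
\end{lemma}

\begin{proof}
Fix a pair $(I,\kappa)$ from the countable family in the proof of proposition \ref{decayProposition}. At scale $n$, put $\delta:=\exp(-n^{1/40})$. Let ${\mathcal N}_n$ be the set of real $E$ such that $\|T(l,r)\|_2\le\re^{G(l,r)}$ for some sparse $(l,r]\subset(0,4n]$ with $r-l\ge n/4$. It is a union of $O(n^3)$ closed intervals.

Choose a non-random maximal $\delta$-separated subset of $I$; it has $O(1/\delta)$ points. By proposition \ref{growthProposition}(3) and the Borel--Cantelli lemma, almost surely none of these points lies in ${\mathcal N}_n$ when $n$ is large. Every point of $I\cap{\mathcal N}_n$ is then within $\delta$ of an endpoint of one of the intervals.

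Let ${\mathcal N}_n'$ be the union of $I\cap{\mathcal N}_n$ with the $\delta$-neighbourhoods of the zeros of all the $D(l,r)$, $0\le l<r\le4n$. For large $n$, this set is covered by $O(n^3)$ intervals of length $2\delta$. Hence the energies that belong to ${\mathcal N}_n'$ at infinitely many scales form a set of Hausdorff dimension zero.

Let $E\in I$ lie outside that set. Let $n\le k<2n$ with $n$ large, and let $(l,r]$ be either $(0,k]$ or $(k+1,2k]$. By (\ref{runs}), removing $O(\ln^2n)$ sites from its ends leaves an interval $(l',r']$ to which (\ref{positive}) applies. This interval is sparse, by lemma \ref{resonanceLemma}. Applying lemma \ref{interlacingLemma}(2) to the four entries of $T(l',r')$, we get
$$
G(l',r')\le\ln\|T(l',r')(E)\|_2\le\ln|D(l,r)(E)|+O(n^{1/40}\ln^2n)\,.
$$
In the light case, the left-hand side is $\kappa k-o(k)$. In the heavy case, its ratio to $k$ tends to infinity, by the strong law of large numbers for the truncated weights $\min\{y_j,M\}$ with $M$ arbitrary.

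Taking the union of the exceptional sets over all pairs $(I,\kappa)$ gives both lower bounds. In the light case, the upper bound on $|D_k|$ comes from lemma \ref{upperLemma}.
\end{proof}

\begin{proof}[Proof of the third statement of theorem \ref{mainTheorem}]
Let $E>0$ satisfy the conclusions of lemma \ref{cutLemma}. By (\ref{difference}), $F_k(E)$ converges to a real number $F_\infty$, and for large $k$
$$
F_\infty-F_k(E)=\sum_{j\ge k}\frac1{D_j(E)D_{j+1}(E)}\,.
$$
Hence $\limsup k^{-1}\ln|F_\infty-F_k|\le-2\gamma(E)$, which settles the rate in the heavy case. In the light case, we also have
$$
|F_{2k}-F_k|=\left|\frac{D(k+1,2k)}{D_kD_{2k}}\right|\ge\re^{-(2\gamma(E)+o(1))k}\,,\quad|F_\infty-F_{2k}|\le\re^{-(4\gamma(E)-o(1))k}\,.
$$
Since $\gamma(E)>0$, this gives the matching lower bound.

The zeros of $D_j$ are real, so $|D_j(E+\ri\varepsilon)|\ge|D_j(E)|$. Dominated convergence in the series above shows that $F(E+\ri\varepsilon)\to F_\infty$ as $\varepsilon\to0+$. As $F$ maps the upper half-plane into the lower one, Lindel\"of's theorem shows that the limit is non-tangential. Complex conjugation gives the same limit from the other side of the cut. The map $E\mapsto-1/E^2$ preserves angles and Hausdorff dimension, so the first assertion is proved.

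The Gaussian quadrature measures of $\tau$ converge weakly to $\tau$, and their atoms are the poles of the $F_k$. These poles are therefore dense in $(0,\sqrt{\lambda_*})$. For each $M$, the set where $\sup_k|F_k|>M$ is thus open and dense in that interval. Intersect these sets over integer $M$ and delete the countably many poles. Baire's theorem gives the second assertion.
\end{proof}

\section{An illustration: the gamma distribution}
\label{gammaSection}

For gamma-distributed coefficients, every rate in theorem \ref{mainTheorem} can be written in terms of the Bessel functions $K_a$, $J_a$ and $Y_a$.

\begin{corollary}
Let $\mu$ have a density proportional to $s^{a-1}\re^{-s/b}$, where $a,b>0$, and put
$$
\chi(\lambda):=\partial_a\ln\left[J_a^2\left(\frac2{b\sqrt\lambda}\right)+Y_a^2\left(\frac2{b\sqrt\lambda}\right)\right],\quad\lambda>0\,.
$$
Almost surely, the following statements hold.
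\begin{enumerate}
\item The measure $\sigma$ is purely atomic, and its atoms are dense in $[0,\infty)$. At each atom, $n^{-1}\ln\sum_{k\ge n}\psi_k(\lambda)^2\to-2\chi(\lambda)$.
\item Locally uniformly in ${\mathbb C}\backslash\RR_-$,
$$
\frac{\ln|S(t)-S_n(t)|}n\longrightarrow-2\,\partial_a\ln\left|K_a\left(\frac{2\sqrt t}b\right)\right|.
$$
\item For all $t<0$ outside a set of Hausdorff dimension zero, the same quotient tends to $-\chi(-1/t)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem 1 of Marklof \emph{et al.} (2007) states that, almost surely, the limit in (2) holds for Lebesgue-almost every $t\in{\mathbb C}\backslash\RR_-$. Compare this with (\ref{rate}). Both rates are continuous in $t$, so $\gamma_\mu(t)=\partial_a\ln|K_a(2\sqrt t/b)|$ everywhere off the cut.

For $z>0$, we have $|K_a(\pm\ri z)|^2=\frac{\pi^2}4\left(J_a^2(z)+Y_a^2(z)\right)>0$. The last assertion of lemma \ref{upperLemma} therefore gives $2\gamma_\mu(-1/\lambda)=\chi(\lambda)$. Now apply theorem \ref{mainTheorem} with $s_*=0$.
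\end{proof}

Since the atoms are dense, $S$ is unbounded near every point of the cut, on either side. The cut is thus a natural boundary. Nevertheless, the Pad\'e approximants converge exponentially fast at all of its points except for a set of dimension zero.

\appendix

\section{Proof of proposition \ref{keyProposition}}
\label{keyAppendix}

Let $\Pi(g)f:=f\circ g^{-1}$ be the unitary representation of $\text{SL}(2,\RR)$ on $L^2(\RR^2)$.

\begin{lemma}
There are $C$ and $\rho\in(0,1)$ such that $\|\EE\,\Pi(T_k)\|\le C\rho^k$ for all $E\in I$ and $k\ge1$.
\label{gapLemma}
\end{lemma}

\begin{proof}
Write $A_j=N(d_j)\Theta$, where
$$
N(d):=\begin{pmatrix}1&d\\0&1\end{pmatrix},\quad\Theta:=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
$$
and let $M:=\EE\,\Pi(N(d_1))$. This is a normal contraction, and $\EE\,\Pi(T_k)=(M\Pi(\Theta))^k$. It suffices to show that $\|M\Pi(\Theta)M\|\le1-\varepsilon$ for some $\varepsilon>0$ independent of $E\in I$.

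Since the $\omega_j$ are non-constant, there is $h>0$ such that $\PP(|d_1-d_2|\ge h)\ge h$ for all $E\in I$. Fix an integer $m\ge2/h$, and let ${\mathcal C}:=\{(x,x'):|x|<|x'|\}$. We claim that
\begin{equation}
\|f\|=1\;\text{ and }\;\|Mf\|\ge1-\varepsilon\quad\Longrightarrow\quad\|f1_{\mathcal C}\|\le\tfrac12+6m\sqrt{\varepsilon/h}\,.
\label{cone}
\end{equation}
Indeed,
$$
\EE\,\|f-\Pi(N(d_1-d_2))f\|^2=2-2\|Mf\|^2\le4\varepsilon\,.
$$
So $\|f-\Pi(N(d))f\|\le2\sqrt{\varepsilon/h}$ for some $d$ with $|d|\ge h$. The four cones $N(jmd)\,{\mathcal C}$, $0\le j\le3$, are disjoint, and so $f$ has norm at most $1/2$ on one of them. Moving that cone back to ${\mathcal C}$ takes at most $3m$ steps of $N(-d)$. This proves (\ref{cone}).

Suppose now that $\|f_0\|=1$ and $\|M\Pi(\Theta)Mf_0\|>1-\varepsilon$. Put $f:=Mf_0/\|Mf_0\|$. Then
$$
\|Mf\|=\|M^*f\|\ge\|Mf_0\|>1-\varepsilon\quad\text{and}\quad\|M\Pi(\Theta)f\|>1-\varepsilon\,.
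$$
Hence the bound in (\ref{cone}) holds for the norm of $f$ on both ${\mathcal C}$ and $\Theta^{-1}{\mathcal C}$. These cones partition the plane up to a null set, so the squares of the two norms add up to $1$. This is impossible if $\varepsilon$ is small enough.
\end{proof}

We turn to the proposition. Complete $\xi$ and $\eta$ to positively oriented orthonormal frames $(\xi,\xi')$ and $(\eta',\eta)$. Define
\begin{align*}
\Omega&:=\left\{x\xi+x'\xi':\;R\le|x|\le R^2,\;|xx'|\le1\right\},\\
\Omega'&:=\left\{X\eta'+X'\eta:\;|X|,|X'|\le R^4,\;|XX'|\le4\right\}.
\end{align*}
Their areas are $|\Omega|=4\ln R$ and $|\Omega'|=16+16\ln(R^8/4)\le128\ln R$.

Let $g\in\text{SL}(2,\RR)$ satisfy $\|g\|\le R$ and $|\langle\eta,g\xi\rangle|\le R^{-5}$. In the chosen frames, $g$ acts by
$$
X=\alpha x+\alpha'x'\,,\quad X'=\beta x+\beta'x'\,,
$$
where $\alpha\beta'-\alpha'\beta=1$, all four coefficients are at most $R$ in modulus, and $|\beta|\le R^{-5}$. On $\Omega$ we have $|x'|\le1/R$. Hence $|X|,|X'|\le R^4$, and
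$$
|XX'|\le|\alpha\beta|\,x^2+|1+2\alpha'\beta|\,|xx'|+|\alpha'\beta'|\,x'^2\le1+2+1\,.
$$
Thus $g\Omega\subset\Omega'$. If $P$ denotes the probability in the proposition, lemma \ref{gapLemma} gives
$$
P\,|\Omega|\le\EE\,|T_k\Omega\cap\Omega'|=\left\langle\EE\,\Pi(T_k)1_\Omega,\,1_{\Omega'}\right\rangle\le C\rho^k\,|\Omega|^{1/2}|\Omega'|^{1/2}\,.
$$
Therefore $P\le6C\rho^k$, whatever the value of $R$.

Finally, the image of the unit disc under $T_k$ contains the disc of radius $1/\|T_k\|$ about the origin. Testing lemma \ref{gapLemma} on the indicator of the unit disc gives $\EE\|T_k\|^{-2}\le C\rho^k$. By Jensen's inequality and subadditivity, $\gamma\ge\frac12\ln(1/\rho)$ on $I$. \qed

\section{Proof of lemma \ref{heavyLemma}}
\label{heavyAppendix}

Let $v_j:=T_je_1/|T_je_1|$, with $v_0=e_1$, and let $\eta_j$ be a unit vector maximally stretched by $A_j$. The loss at site $j$ is $\Delta_j:=\ln\|A_j\|-\ln|A_jv_{j-1}|$. It satisfies
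$$
0\le\Delta_j\le\min\left\{2y_j,\;-\ln|\langle\eta_j,v_{j-1}\rangle|\right\}.
$$
By (\ref{weights}),
\begin{equation}
0\le\Sigma(0,k)-\ln\|T_k\|\le2C_Ik+\sum_{j=1}^k\Delta_j\,.
\label{loss}
\end{equation}
Since $y_j\ge1$ and $\EE y_1=\infty$, the strong law and bounded convergence give
\begin{equation}
\EE\left[k/\Sigma(0,k)\right]\longrightarrow0\,.
\label{superlinear}
\end{equation}

Given $\varepsilon>0$, choose an integer $p$ with $C\rho^p\le\varepsilon$, where $C$ and $\rho$ come from proposition \ref{keyProposition}. Then choose $R_0\ge2$ with $\PP(\Sigma(0,p)>\ln R_0)\le\varepsilon$.

Let $p<j\le k$, and condition on all the sites outside the window $(j-1-p,\,j-1]$. This fixes $\eta_j$, $y_j$ and $v_{j-1-p}$. With conditional probability at least $1-2\varepsilon$, the transfer matrix $g$ of the window satisfies
$$
\|g\|\le R_0\quad\text{and}\quad|\langle\eta_j,gv_{j-1-p}\rangle|>R_0^{-5}\,,
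$$
and then $\Delta_j\le6\ln R_0$. So the conditional expectation of $\Delta_j$ is at most $6\ln R_0+4\varepsilon y_j$.

Let $\Sigma'$ be the sum of the $k-p$ weights in $(0,k]$ that lie outside the window. One of these is $y_j$. By exchangeability,
$$
\EE\frac{\Delta_j}{\Sigma(0,k)}\le\EE\frac{6\ln R_0+4\varepsilon y_j}{\Sigma'}=\EE\frac{6\ln R_0}{\Sigma(0,k-p)}+\frac{4\varepsilon}{k-p}\,.
$$
For $j\le p$, we simply use $\EE[\Delta_j/\Sigma(0,k)]\le2/k$. Summing over $j$, and using (\ref{loss}) and (\ref{superlinear}), we obtain
$$
\limsup_{k\to\infty}\;\sup_{E\in I}\;\EE\left|1-\frac{\ln\|T_k\|}{\Sigma(0,k)}\right|\le4\varepsilon\,.
$$
As $\varepsilon$ is arbitrary, the lemma follows. \qed

\end{document}
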